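# The existence axiom fails in ω-categorical and in one-based NSOP₁ theories, but Kim-independence is always defined over sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mutchnik constructed an NSOP₁ theory in which a type forks over its own domain. We show that such a theory can be ω-categorical in a finite language, and that such a theory can be one-based. We then show that in every NSOP₁ theory Kim-independence extends to arbitrary base sets, with Kim's lemma, symmetry, transitivity, local character and the independence theorem for Lascar types. In particular, every NSOP₁ theory is G-compact. This answers two questions of Mutchnik and one of Ramsey.

## 1. Introduction

A theory satisfies the *existence axiom* if no type $p\in S(A)$ forks over $A$.

**Previous results.** Kaplan and Ramsey [KR1, KR2] developed Kim-independence over *models* of NSOP₁ theories. Dobrowolski, Kim and Ramsey [DKR] and Chernikov, Kim and Ramsey [CKR] extended this theory to arbitrary sets, and obtained G-compactness, *assuming the existence axiom*. Without that assumption, Kim, Kim and Lee [KKL] showed that no type Kim-forks over its domain in the sense of [DKR].

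Mutchnik [M] proved that some NSOP₁ theory fails the existence axiom. His example is neither ω-categorical nor one-based, and he asks whether either property implies existence [M, Questions 4.1 and 4.3]. The first question is asked also for NSOP theories. Here an NSOP₁ theory is *one-based* if $\operatorname{acl}^{eq}(Ma)\cap\operatorname{acl}^{eq}(Mb)=M^{eq}$ implies that $a,b$ are Kim-independent over the model $M$.

Mutchnik also records Ramsey's question whether *Kim-independence is defined over sets* in every NSOP₁ theory [M, Remark on Kim-independence in §2, and Question 4.4]. This asks for a relation over arbitrary sets with strong finite character, monotonicity, existence, extension, symmetry, the independence theorem and witnessing. To my knowledge, all three questions have remained open.

**New results.** The first two theorems strengthen Mutchnik's theorem.

**Theorem A.** *There is an ω-categorical NSOP₁ theory in a finite language that fails the existence axiom over $\emptyset$.*

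**Theorem B.** *There is a countable one-based NSOP₁ theory that fails the existence axiom over $\emptyset$.*

**Theorem C.** *In every NSOP₁ theory $T$ there is an invariant relation $a\downarrow_A b$, defined over all sets $A$, with the following properties.*

1. *Over models it is Kim-independence. If $T$ satisfies the existence axiom, it is the relation of [DKR].*
2. *It satisfies monotonicity, existence ($a\downarrow_A A$) and extension. It has strong finite character: $a\downarrow_A b$ fails exactly when $\operatorname{tp}(a/Ab)$ contains a formula that divides generically over $A$ (Definition 5.5).*
3. *It is symmetric.*
4. *(Independence theorem.) If $a_0\equiv^L_A a_1$, $a_0\downarrow_A b$, $a_1\downarrow_A c$ and $b\downarrow_A c$, then some $a\downarrow_A bc$ satisfies $a\equiv^L_{Ab}a_0$ and $a\equiv^L_{Ac}a_1$.*
5. *(Witnessing.) Let $(b_i)_{i<\omega}$ be $A$-indiscernible with $b_i\downarrow_A b_{<i}$ for all $i$, and let $\varphi\in L(A)$. Then $\varphi(x,b_0)$ divides generically over $A$ iff $\{\varphi(x,b_i):i<\omega\}$ is inconsistent.*
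6. *(Transitivity.) If $A\subseteq B$, $a\downarrow_A B$ and $a\downarrow_B c$, then $a\downarrow_A Bc$.*
7. *(Local character.) For finite $a$ and any $B$, there is $A\subseteq B$ with $|A|\le|T|$ and $a\downarrow_A B$.*

**Corollary D.** *In an NSOP₁ theory, $a\equiv^L_A b$ iff there are $c$ and models $M,M'\supseteq A$ with $a\equiv_M c\equiv_{M'}b$. Hence every NSOP₁ theory is G-compact over every set.*

Since NSOP₁ = NSOP₃ by [M2] and [Ch], Theorem C and Corollary D apply to all NSOP₃ theories. That equality is not used below. I do not know whether one theory can witness both Theorems A and B.

**Sources of ideas.** The use of a sort indexing paradoxical colourings comes from [M] and [CHK+]. The graph in §3 is an instance of Hrushovski's ω-categorical construction (see [E1]). Orienting sparse graphs by Hall's theorem follows Evans [E2]; see also [EHN]. Theorem C uses the fundamental order of Lascar and Poizat [LP]. Our minimal classes correspond to minimal flows of types, as studied by Newelski [N].

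Sections 5 and 6 are independent of Sections 3 and 4.

## 2. Conventions and quoted results

We work in a monster model $\mathfrak C$. Sets and tuples are small and may be infinite. Models are identified with enumerations of them. Lascar equivalence $\equiv^L_A$ is the transitive closure of "having the same type over some model containing $A$".

We write $a\downarrow^u_M b$ if $\operatorname{tp}(a/Mb)$ is finitely satisfiable in $M$. A formula *Kim-divides* over $M$ if it is inconsistent along a Morley sequence of an $M$-invariant type. We write $a\downarrow^K_M b$ if $\operatorname{tp}(a/Mb)$ does not *Kim-fork*, that is, does not imply a finite disjunction of such formulas. A *Kim-Morley sequence* over $M$ is an $M$-indiscernible sequence $(b_i)_{i<\omega}$ with $b_i\downarrow^K_M b_{<i}$.

**Fact 2.1** ([KR1, Proposition 2.4]). $T$ has SOP₁ if there are $\varphi$, $k$ and $(c_i,c_i')_{i<\omega}$ such that $c_i\equiv_{c_{<i}c'_{<i}}c_i'$ for all $i$, the set $\{\varphi(x,c_i)\}_i$ is consistent, and $\{\varphi(x,c_i')\}_i$ is $k$-inconsistent.

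**Fact 2.2** ([CR, Proposition 5.6 and Theorem 5.7]). $T$ is NSOP₁ provided the following holds. Let $M$ be a model and $a_0b_0\equiv_M a_1b_1$ finite tuples. Suppose each of the pairs $(a_0,b_0)$, $(a_1,b_1)$, $(b_0,b_1)$ is $\downarrow^u_M$-independent in one order or the other. Then some $a$ satisfies $ab_0\equiv_M ab_1\equiv_M a_0b_0$.

**Fact 2.3.** Let $T$ be NSOP₁ and $M$ a model.

* **(K1)** [KR1] Kim-forking equals Kim-dividing over $M$. The relation $\downarrow^K_M$ is symmetric, has extension, and is implied by $\downarrow^u_M$.
* **(K2)** [KR1] If $a_0\equiv_M a_1$, $a_0\downarrow^K_M b$, $a_1\downarrow^K_M c$ and $b\downarrow^K_M c$, then some $a\downarrow^K_M bc$ satisfies $a\equiv_{Mb}a_0$ and $a\equiv_{Mc}a_1$.
* **(K3)** [KR1, Lemma 7.6], [KR2, main theorem] If $(b_i)$ is Kim-Morley over $M$ and $\varphi\in L(M)$, then $\varphi(x,b_0)$ Kim-divides over $M$ iff $\{\varphi(x,b_i)\}_i$ is inconsistent.
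* **(K4)** [KR2, §2] If $I=(b_i)$ is Kim-Morley over $M$ and $a\downarrow^K_M b_0$, then some $a'\downarrow^K_M I$ satisfies $a'b_i\equiv_M ab_0$ for all $i$.

**Triangles.** Each of our examples has an invariant closure operator $\operatorname{cl}$. Let $N$ be closed and $a_0\equiv_N a_1$. Suppose that $\operatorname{cl}(Ns)\cap\operatorname{cl}(Nt)=N$ for $(s,t)=(a_0,b_0),(a_1,b_1),(b_0,b_1)$. The *triangle* of these data consists of the following structures.

Put $D_2=\operatorname{cl}(Nb_0)$, $D_3=\operatorname{cl}(Nb_1)$ and $D_{23}=\operatorname{cl}(Nb_0b_1)$. Let $D_{12}$ be an abstract copy of $\operatorname{cl}(Na_0b_0)$ over $D_2$, and $D_{13}$ an abstract copy of $\operatorname{cl}(Na_1b_1)$ over $D_3$. Identify the copies of $\operatorname{cl}(Na_0)$ and $\operatorname{cl}(Na_1)$ by an isomorphism over $N$ sending $a_0$ to $a_1$, and call the result $D_1$. Make no other identifications.

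Thus the *faces* $D_{ij}$ satisfy $D_{ij}\cap D_{ik}=D_i$.

## 3. Proof of Theorem A

### Sparse graphs

For a finite set $S$ of vertices of a graph, put $\delta(S)=2|S|-e(S)$, where $e(S)$ counts the edges inside $S$. Then
$$\delta(S\cup S')\le\delta(S)+\delta(S')-\delta(S\cap S'),\tag{1}$$
with equality iff no edge joins $S\setminus S'$ to $S'\setminus S$.

For finite $A\subseteq B$, write $A\le B$ if $\delta(S)>\delta(A)$ whenever $A\subsetneq S\subseteq B$. Write $A\le^*B$ if the same holds with $\ge$. By (1), for $S\subseteq B$,
$$A\le^*B\ \Rightarrow\ \delta(S\cap A)\le\delta(S),\quad\text{strictly if }A\le B\text{ and }S\not\subseteq A.\tag{2}$$

It follows that $\le$ is transitive and that $\le$-subsets of $B$ are closed under intersection. It also follows that a maximal superset of $S$ with least possible $\delta$ is the smallest $\le$-subset containing $S$. We call it the *graph closure* of $S$.

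Consider the following condition on a graph:
$$|S|\le 3^{\delta(S)}\quad\text{for every finite vertex set }S.\tag{H}$$

**Lemma 3.1.**
(a) *If a finite graph is the union of at most three $\le$-subsets satisfying (H), then it satisfies (H).*
(b) *If $A\le^*B$, each edge of $B$ not inside $A$ can be assigned to one of its endpoints outside $A$, with at most two edges assigned to each vertex.*

*Proof.* (a) If $S$ lies in none of the pieces, then by (2) it meets each piece in at most $3^{\delta(S)-1}$ vertices.

(b) Let $F$ be a set of such edges, and $U$ the set of their endpoints outside $A$. Then $|F|\le e(A\cup U)-e(A)\le2|U|$. Apply Hall's theorem. ∎

### The theory

There are three sorts: vertices $V$, parameters $P$ and colours $Q$. The language has a binary relation $E$ on $V$ and functions $g:V^2\to Q$ and $f_1,f_2:P\times V\to Q$.

Let $\mathcal K$ be the class of finite structures, with empty sorts allowed, in which $(V,E)$ is a graph satisfying (H), $g$ is symmetric, and for all $x,u,v$,
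$$E(u,v)\ \Rightarrow\ g(u,v)\in\{f_1(x,u),f_2(x,u),f_1(x,v),f_2(x,v)\}.\tag{3}$$
For structures, $A\le B$ means that $A$ is a substructure of $B$ and $V(A)\le V(B)$. We apply $\delta$ and $\le^*$ to the vertex parts of sets.

Lemma 3.1(b) has the following consequence.

> **(Ext)** Suppose $g$ is defined on a finite graph $D$. If $f_1(x,\cdot),f_2(x,\cdot)$ are defined and satisfy (3) on some $A\le^*D$, then they extend to $D$ so as to satisfy (3).

Indeed, for $u\notin A$, let the two values $f_i(x,u)$ include the colours of the edges assigned to $u$.

The class $(\mathcal K,\le)$ has disjoint amalgamation. Given $A\le B_1,B_2$ with $B_1\cap B_2=A$, take the union with no new edges. Each $V(B_i)$ is a $\le$-subset of the union, so (H) holds by Lemma 3.1(a). Extend $g$ symmetrically in any way. For $x\in P(A)$, condition (3) already holds. For $x\in P(B_i)\setminus A$, use (Ext). Also $\emptyset\le B$ for all $B\in\mathcal K$, by (H).

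The Fraïssé construction now gives a countable structure $\mathcal M$, the union of a $\le$-chain from $\mathcal K$. Call a finite substructure $A$ *closed* if $A\le B$ for all finite substructures $B\supseteq A$. Then:

* if $A$ is closed and $A\le B\in\mathcal K$, then $B$ embeds over $A$ with closed image;
* isomorphisms between finite closed substructures extend to automorphisms.

The smallest closed substructure $\operatorname{cl}(S)$ containing a finite set $S$ is generated by $S$ and the graph closure of $V(S)$. That graph closure has at most $3^{2|S|}$ vertices by (H). The functions produce only colours and take no colours as arguments. So $|\operatorname{cl}(S)|$ is bounded in terms of $|S|$.

Thus $\operatorname{Aut}(\mathcal M)$ has finitely many orbits on $n$-tuples for each $n$, and $T_A=\operatorname{Th}(\mathcal M)$ is ω-categorical. In particular closedness is definable, and both bulleted properties hold in $\mathfrak C$.

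### Failure of existence

Take a closed substructure $B$ consisting of adjacent vertices $u,v$ and distinct colours $c_0,c$, with $g(u,u)=g(v,v)=c_0$ and $g(u,v)=c$. Since $2<3$, we have $\{u,c_0\}\le B$. Amalgamating copies of $B$ over $\{u,c_0\}$ shows that $c$ has infinitely many conjugates over $u$.

Hence $f_i(x,u)=c$ divides over $\emptyset$, and so does $f_i(x,v)=c$. By (3), these four formulas cover the nonempty sort $P$. So every type over $\emptyset$ in the sort $P$ forks over $\emptyset$.

### $T_A$ is NSOP₁

Let $N\subseteq A,B$ be finite closed sets. Call $A,B$ *free over $N$* if $A\cap B=N$, no edge joins $A\setminus N$ to $B\setminus N$, and $A\cup B\le^*\operatorname{cl}(AB)$.

**Lemma 3.2.** *Let $a\downarrow^u_M b$ with $a,b$ finite. There is a finite $N_0\subseteq M$ with the following property. If $N_0\subseteq N\subseteq M$, $N$ is finite, and $\operatorname{cl}(Nb)\cap M=N$, then $A=\operatorname{cl}(Na)$ and $B=\operatorname{cl}(Nb)$ are free over $N$.*

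*Proof.* Let $d(S)=\delta(\operatorname{cl}(S))$, which is the least value of $\delta$ on finite supersets of $S$. This function is monotone, and it is submodular by (1). So $d(b/S)=d(Sb)-d(S)$ is a nonnegative integer that does not increase with $S$. Choose a finite $N_0\subseteq M$ minimizing it.

By ω-categoricity and finite satisfiability, there is $a'\in M$ with $a'\equiv_B a$. Then $A\cap B=\operatorname{cl}(Na')\cap B\subseteq M\cap B=N$. Moreover $d(b/Na)=d(b/Na')=d(b/N)$. Therefore
$$\delta(\operatorname{cl}(AB))=\delta(A)+\delta(B)-\delta(N)\ge\delta(A\cup B)\ge\delta(\operatorname{cl}(AB)).$$
Both inequalities are equalities. The first excludes cross edges, and the second gives $A\cup B\le^*\operatorname{cl}(AB)$. ∎

Take $M,a_0,b_0,a_1,b_1$ as in Fact 2.2. For a sufficiently large finite $N_1\subseteq M$, put $N=\operatorname{cl}(N_1a_0a_1b_0b_1)\cap M$. Lemma 3.2 applies over $N$ to all three pairs. Form their triangle, and let $D$ be the union of the faces, with no new edges.

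There are no edges between $D_2\setminus N$ and $D_3\setminus N$. So for $S\subseteq V(D)$,
$$\delta(S)=\delta(S\cap D_{12})+\big[\delta(S\cap D_{13})-\delta(S\cap D_1)\big]+\big[\delta(S\cap D_{23})-\delta(S\cap(D_2\cup D_3))\big].$$
Both brackets are nonnegative by (2). Taking $S\supseteq V(D_{12}\cup D_{13})$ shows that $D_{12}\cup D_{13}\le^*D$.

Now let $S\supsetneq V(D_{12})$. The first bracket is positive unless $S\cap D_{13}=V(D_1)$. In that case $S\cap(D_2\cup D_3)=V(D_2)\subsetneq S\cap D_{23}$, so the second bracket is positive. Thus $V(D_{12})\le V(D)$. These conclusions hold for all permutations of the indices, so $D$ satisfies (H) by Lemma 3.1(a).

Extend $g$ symmetrically to $D$. Closure adds no parameters, so every $x\in P(D)$ lies in some $D_i$.

* If $x\in N$, the functions $f_1(x,\cdot),f_2(x,\cdot)$ are already total. They satisfy (3) because every edge lies in a face.
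* If, say, $x\in D_1\setminus N$, they are defined and satisfy (3) on $D_{12}\cup D_{13}$. Extend them by (Ext).

Now $D\in\mathcal K$ and every face is $\le D$. Embed $D$ in $\mathfrak C$ over $D_{23}$ with closed image. The image $a$ of the copy of $a_0$ satisfies $ab_0\equiv_N a_0b_0$ and $ab_1\equiv_N a_1b_1$. Since $N_1$ was arbitrarily large, compactness gives such an $a$ over $M$. By Fact 2.2, $T_A$ is NSOP₁. This proves Theorem A. ∎

## 4. Proof of Theorem B

There are a vertex sort $V$ and parameter sorts $P_n$ for $n\ge1$. A *system* is a forest on $V$ together with integers $w_x(u,v)\ge0$, for $x\in P_n$ and adjacent $u,v$, such that
$$w_x(u,v)+w_x(v,u)=n,\qquad \sum_v w_x(u,v)\le n+1.$$
Thus $x$ divides $n$ tokens on each edge between its endpoints, and each vertex holds at most $n+1$ of these $x$-tokens. The language consists of the edge relation and the ternary relations "$w_x(u,v)=k$". A system is *full* if all the displayed inequalities are equalities. Full systems form an elementary class.

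A set of vertices is *convex* if it contains every path between two of its points. For a subsystem $A\subseteq B$, write $A\le B$, and call $A$ *closed*, if $V(A)$ is convex and $w_x(u,v)=0$ whenever $x,u\in A$ and $v\notin A$ is adjacent to $u$. The second condition is automatic if $A$ is full. Closed subsystems of full systems are full.

Every set $S$ has a closure $\operatorname{cl}(S)\subseteq\operatorname{acl}(S)$, obtained by repeatedly adding paths and those $v$ with $w_x(u,v)>0$. Closure adds no parameters.

We use the following observation repeatedly. Suppose forests $F_1,F_2$ meet in a common induced subgraph $S$ that is convex in $F_2$. Then each component of $F_2\setminus S$ has at most one edge to $S$. Hence $F_1\cup F_2$ is a forest in which $F_1$ is convex.

**Lemma 4.1.** *Let $S$ be a set of vertices in a forest, and let $n\ge1$. Suppose that $S$ is convex, or that $S$ is a union of $t$ connected sets at pairwise distance greater than $nt$. Put $n$ tokens on each edge not inside $S$. These tokens can be given to endpoints outside $S$, with at most $n+1$ given to each vertex.*

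*Proof.* For a finite $U$ disjoint from $S$, let $e_U$ count the edges inside $S\cup U$ but not inside $S$. By Hall's theorem and compactness, it suffices to show $ne_U\le(n+1)|U|$.

If $S$ is convex, each component of $U$ has at most one edge to $S$, so $e_U\le|U|$. The same holds in the second case when $|U|<nt$. When $|U|\ge nt$, contract each of the $t$ connected sets to a point. The result is a forest, so $e_U\le|U|+t$, which suffices. ∎

Every system $D$ can be *filled*: it extends to a full system of size at most $|D|+\aleph_0$ in which $V(D)$ is convex. If $u$ holds too few $x$-tokens, attach a new leaf to $u$. Give $u$ one $x$-token of the new edge, and give the leaf all other tokens of that edge, for all parameters. Then iterate.

Full systems amalgamate over closed subsystems. Take the union of the two forests, use Lemma 4.1 for the parameters outside the base, and fill. A chain construction of length $\omega_1$ therefore gives a full system $R$ with the following property for countable $A,B$:

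> **(Rich)** If $A$ is closed and $B\ge A$ is full, then $B$ embeds over $A$ with closed image.

Let $T_B=\operatorname{Th}(R)$.

**Lemma 4.2.** *The monster model of $T_B$ satisfies (Rich) for all small $A,B$. Consequently, isomorphisms between small closed sets are elementary.*

*Proof.* It suffices to embed $B$ over $A$ so that distinct components go into distinct components. The image is then convex and full.

By compactness, it suffices to treat a finite convex subsystem $B_0\subseteq B$ and $r<\omega$. We must embed $B_0$ over $A_0=A\cap B_0$ with its components at pairwise distance greater than $r$. Let $t$ be the number of components of $B_0$. We may assume $r\ge nt$ whenever $B_0$ meets $P_n$.

We have $A_0\le B_0$, and distinct components of $A_0$ are not connected in $\mathfrak C$. So it is enough to verify this first-order statement in $R$: *every copy of $A_0$ whose components are at pairwise distance greater than $r$ extends to such a copy of $B_0$.*

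Given such a copy, let $C=\operatorname{cl}(A_0)$ in $R$. Let $D$ be the disjoint union of $C$ and $B_0$ over $A_0$, with no new edges. It is a forest in which $C$ is convex. Among paths joining distinct components of $B_0$, a shortest one lies in $C$ and joins distinct components of $A_0$. So its length exceeds $r$.

For $x\in A_0$, all tokens are already distributed, and the bounds hold because $A_0\le B_0$. For $x\in C\setminus A_0$, use the first case of Lemma 4.1 with $S=V(C)$. For $x\in B_0\setminus A_0$, use the second case with $S=V(B_0)$. Fill $D$ and embed the result in $R$ over $C$ with closed image. Distances are preserved, as required.

The last assertion follows by back-and-forth. ∎

**Failure of existence.** Every edge $\{u,v\}$ is closed, so all ordered edges have the same type. Every vertex has infinite degree by (Rich). Hence, for $x$ of sort $P_1$, the formulas $w_x(u,v)=1$ and $w_x(v,u)=1$ both 3-divide over $\emptyset$. They cover $P_1$, so existence fails over $\emptyset$.

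**Lemma 4.3.** *Let $A,B$ be closed sets whose intersection is a model $M$. Then $V(A\cup B)$ is convex, and no edge joins $A\setminus M$ to $B\setminus M$.*

*Proof.* For $x\in P_1(M)$, one endpoint of such an edge would hold its $x$-token. This contradicts closedness of $A$ or of $B$.

If convexity fails, there is a path of some length $\ell\ge2$ with endpoints in $A\cup B$ and interior outside $A\cup B$. Take $x\in P_\ell(M)$. By closedness, all $\ell^2$ of the $x$-tokens on this path are held by its $\ell-1$ interior vertices. These vertices hold at most $(\ell-1)(\ell+1)<\ell^2$ tokens, a contradiction. ∎

Write $a\downarrow^*_M b$ if $\operatorname{cl}(Ma)\cap\operatorname{cl}(Mb)=M$. This relation is symmetric. It is implied by $\downarrow^u_M$, because $\operatorname{cl}\subseteq\operatorname{acl}$. We claim that it satisfies the independence theorem in the form (K2).

Let $a_0\equiv_M a_1$, $a_0\downarrow^*_M b_0$, $a_1\downarrow^*_M b_1$ and $b_0\downarrow^*_M b_1$. Form the triangle over $M$, and let $D$ be the union of its faces. The graph $D_{12}\cup D_{13}$ is a forest in which both faces are convex. By Lemma 4.3, it meets $D_{23}$ in a common induced subgraph $D_2\cup D_3$ that is convex in $D_{23}$. So $D$ is a forest. By symmetry, every face and every union of two faces is convex in $D$.

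For $x\in M$, all tokens are already distributed. The bounds hold because $M$ and the $D_i$ are closed in the faces containing them. For $x\in D_1\setminus M$, the distribution on $D_{12}\cup D_{13}$ satisfies the bounds for the same reason, and it extends to $D$ by Lemma 4.1. Treat $D_2$ and $D_3$ likewise.

Fill $D$ and embed the result over $D_{23}$ with closed image. The images of the faces are full and convex, hence closed. By Lemma 4.2, the image $a$ of the copy of $a_0$ satisfies $ab_i\equiv_M a_ib_i$ for $i=0,1$. Finally, $D_1\cap D_{23}=M$ gives $a\downarrow^*_M b_0b_1$. This proves the claim.

By Fact 2.2, $T_B$ is NSOP₁. If $a\downarrow^*_M b$, iterating the claim shows that $\operatorname{tp}(a/Mb)$ is consistent along a coheir sequence starting with $b$. So $a\downarrow^K_M b$ by (K1) and (K3). Since $\operatorname{cl}\subseteq\operatorname{acl}$, the theory is one-based. This proves Theorem B. ∎

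## 5. Kim's lemma over arbitrary sets

From now on $T$ is any NSOP₁ theory. We fix a base $A$, name its elements by constants, and omit it from the notation. Thus every model contains $A$.

For a tuple $b$ and a set $C$, put
$$[b/C]=\{\varphi(y,z)\in L:\ \models\varphi(b,c)\text{ for some finite, possibly empty, tuple }c\text{ from }C\}.$$
A *class of $b$* is a set $[b/N]$ with $N$ a model. The collection of classes of $b$ depends only on $\operatorname{tp}(b)$, and each class determines this type. A model $N$ is *minimal for $b$* if $[b/N]$ is minimal under inclusion among the classes of $b$.

We use three immediate observations.

* $[b/C]\subseteq[b/N]$ iff $\operatorname{tp}(C/b)$ is finitely satisfiable in $N$.
* For fixed $X$, the condition $[b/C]\subseteq X$ is type-definable in $(b,C)$.
* **(†)** If $[d/M]\subseteq[d/N]$, every statement "$\theta(d,n)$ holds for all $n\in N$" passes from $N$ to $M$. For tuples and sequences inside $d$, this covers $b\equiv_N b'$, indiscernibility over $N$, and $[b/Ne]\subseteq X$.

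**Lemma 5.1.** *Let $N$ be a model and $b$ a possibly empty subtuple of $d$.*

(a) *If $[b/C]\subseteq[b/N]$, there is $C'\equiv_b C$ with $[d/C']\subseteq[d/N]$.*

(b) *If $X$ is a class of $b$, $[b/C]\subseteq X$ and $C\subseteq D$, there is $b'\equiv_C b$ with $[b'/D]\subseteq X$.*

(c) *There is a conjugate $M$ of $N$ that is minimal for $d$ and satisfies $[d/M]\subseteq[d/N]$.*

(d) *If $N$ is minimal for $d$, then it is minimal for $b$.*

*Proof.* (a) Extend $\operatorname{tp}(C/b)$ to a type over $d$ that is finitely satisfiable in $N$.

(b) Write $X=[b/N']$. Since $N'$ is a model, $\operatorname{tp}(C/b)\cup\operatorname{tp}(D)$ is finitely satisfiable in $N'$. Realize a completion over $b$ with the same property. Then move the realization to $D$ by an automorphism.

(c) Let $([d/N_i])_i$ be a chain of classes, with intersection $Y$. Consider the type in $w$ saying that $w\equiv N$ and $[d/w]\subseteq Y$. Each finite part is satisfied in some $N_i$. So the chain has a lower bound, and Zorn's lemma gives a minimal class below $[d/N]$. By (a) with $b$ empty, this class is attained by a conjugate of $N$.

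(d) Suppose $[b/M]\subseteq[b/N]$. By (a), some $M'\equiv_b M$ has $[d/M']\subseteq[d/N]$. Equality holds by minimality, so $[b/M]=[b/N]$. ∎

The next lemma produces a model over which every extension that stays in a given class is an heir.

**Lemma 5.2.** *For each minimal class $X$ of $b$, there is a model $M_X$ with $[b/M_X]=X$ such that, for all $e$,*
$$[b/M_Xe]\subseteq X\ \Longrightarrow\ e\downarrow^u_{M_X}b.$$

*Proof.* Start with $M_0$ such that $[b/M_0]=X$. Given $M_n$, run through all formulas $\psi(y,z)$ over $M_n$, building a chain of models over which $b$ has class $X$. Let $M'$ be the current model when $\psi$ is treated. If some $e$ satisfies $\psi(b,e)$ and $[b/M'e]\subseteq X$, pass to a model containing $M'e$ over which $b$ has class $X$. Such a model exists by Lemma 5.1(b) and an automorphism over $M'e$. Take unions at limits, which preserves the class, and call the final model $M_{n+1}$.

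Put $M_X=\bigcup_n M_n$. Suppose $[b/M_Xe]\subseteq X$ and $\psi(b,e)$ holds, with $\psi$ over $M_X$. Then $e$ was available when $\psi$ was treated. So $\psi(b,z)$ has a solution in $M_X$. ∎

Fix one such pair $(b,M_X)$ for each $X$, and call its conjugates *$X$-pairs*. An *$X$-sequence over $C$* is a $C$-indiscernible sequence $(b_i)_{i<\omega}$ with $[b_i/Cb_{<i}]\subseteq X$ for all $i$. When $C=\emptyset$ we say *$X$-sequence*.

**Lemma 5.3.** *Let $X$ be a minimal class of $b$.*

(a) *If $[b/N]=X$, there is an $X$-sequence over $N$ that starts with $b$ and is Kim-Morley over $N$.*

(b) *If $(b,M)$ is an $X$-pair, every $X$-sequence over $M$ starting with $b$ is Kim-Morley over $M$.*

(c) *If $b$ is a subtuple of $d$ and $[b/N]\subseteq X$, there is $M$ minimal for $d$ such that $[d/M]\subseteq[d/N]$ and $(b,M)$ is an $X$-pair.*

*Proof.* (a) Read a $\mathbb Z$-indexed coheir sequence over $N$ backwards from $b$. Then $b_{<i}\downarrow^u_N b_i$, so $[b_i/Nb_{<i}]=[b_i/N]=X$. The sequence is Kim-Morley by (K1).

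(b) Each $(b_i,M)$ is an $X$-pair, so $b_{<i}\downarrow^u_M b_i$. Apply (K1).

(c) By Lemma 5.1(c), we may assume that $N$ is minimal for $d$. Minimality of $X$ gives $[b/N]=X$. Apply Lemma 5.1(a) with $C=M_X$. ∎

**Proposition 5.4 (Kim's lemma).** *For a formula $\varphi(x,y)$ and a tuple $b$, the following are equivalent.*

1. *$\varphi$ is inconsistent along some $X$-sequence, for some minimal class $X$ of $b$.*
2. *$\varphi$ is inconsistent along every $X$-sequence, for every minimal class $X$ of $b$.*
3. *$\varphi(x,b)$ Kim-divides over some model minimal for $b$.*
4. *$\varphi(x,b)$ Kim-divides over every model minimal for $b$.*

*Proof.* By Lemma 5.3(a) and (K3), we have (2)⇒(4)⇒(3)⇒(1). It remains to prove (1)⇒(2).

*Step 1: one class.* Let $I=(b_i)$ be an $X$-sequence and $N$ any model. Using Lemma 5.1(b) recursively, find $(b_i')\equiv I$ with $[b_i'/Nb'_{<i}]\subseteq X$. Extract an $N$-indiscernible sequence and apply an automorphism. This shows that $I$ is an $X$-sequence over some model.

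By Lemma 5.3(c) and (†), $I$ is an $X$-sequence over some $M$ for which $(b_0,M)$ is an $X$-pair. By Lemma 5.3(b) and (K3), $\varphi$ is inconsistent along $I$ iff $\varphi(x,b)$ Kim-divides over $M_X$. This condition does not depend on $I$.

*Step 2: two classes.* Let $X,X'$ be minimal classes of $b$, and put $\lambda=|T|+|b|$. An *$n$-array over $E$* is a sequence $(c_i,c_i')_{i<n}$ with
$$c_i\equiv_{Ec_{<i}c'_{<i}}c_i',\qquad[c_i/c_{>i}]\subseteq X,\qquad[c_i'/c'_{>i}]\subseteq X'.$$

We claim that for each $n$ there is a small set $S$ containing an $n$-array over every $E\subseteq\mathfrak C$ of size at most $\lambda$. This property of $S$ is invariant under automorphisms. The case $n=0$ is trivial.

Given $S$ for $n$, use Lemma 5.1(b) to choose $c$ with $[c/S]\subseteq X$. Using the same lemma, choose recursively $c^\alpha S^\alpha\equiv cS$ for $\alpha<(2^\lambda)^+$ such that
$$\Big[c^\alpha\Big/\bigcup_{\beta<\alpha}S^\beta\Big]\subseteq X'.$$
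Given $E$, there are $\alpha<\beta$ with $c^\alpha\equiv_E c^\beta$. Place $(c^\alpha,c^\beta)$ in front of an $n$-array over $Ec^\alpha c^\beta$ inside $S^\alpha$. The result is an $(n+1)$-array over $E$. So $\bigcup_\alpha c^\alpha S^\alpha$ works for $n+1$, proving the claim.

The conditions defining an array are type-definable and pass to subsequences. By Ramsey's theorem and compactness, there is an indiscernible $(c_i,c_i')_{i\in\mathbb Z}$ satisfying them with $E=\emptyset$. Then $(c_{-i})_{i<\omega}$ is an $X$-sequence and $(c'_{-i})_{i<\omega}$ is an $X'$-sequence.

If $\varphi$ were consistent along $X$-sequences and inconsistent along $X'$-sequences, Fact 2.1 would give SOP₁. Together with Step 1, this proves (1)⇒(2). ∎

**Definition 5.5.** The formula $\varphi(x,b)$ *divides generically* over $A$ if the conditions of Proposition 5.4 hold. We write $a\downarrow_A b$ if no formula of $\operatorname{tp}(a/Ab)$ divides generically over $A$.

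By Lemma 5.1(d), adding unused parameters to $b$ does not affect generic dividing.

## 6. Proof of Theorem C and Corollary D

Proposition 5.4, (K1) and compactness give the following at once.

**Lemma 6.1.** *Let $M$ be minimal for $b$. Let $(b_i)$ be an $X$-sequence starting with $b$, for any minimal class $X$ of $b$. The following are equivalent:*

* *$a\downarrow b$;*
* *some $a'\equiv_b a$ satisfies $a'\downarrow^K_M b$;*
* *some $a'$ satisfies $a'b_i\equiv ab$ for all $i$.*

*In particular, $M\downarrow b$.*

### Basic properties

Invariance, monotonicity, existence and strong finite character follow from the definition.

For extension, suppose $a\downarrow b$ and let $d$ be any tuple. Take $M$ minimal for $bd$, hence for $b$. Lemma 6.1 and (K1) give $a'\equiv_b a$ with $a'\downarrow^K_M bd$. Then $a'\downarrow bd$. This proves part (2).

Extension can preserve Lascar types. First find a model $N\supseteq b$ with $a\downarrow N$, and then extend $\operatorname{tp}(a/N)$. This gives:

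> **(LE)** If $a\downarrow b$, then for every $d$ there is $a'\equiv^L_b a$ with $a'\downarrow bd$. Equivalently, there is $d'\equiv^L_b d$ with $a\downarrow bd'$.

### Lifting and symmetry

Fix a minimal class $X$ of $b$. Say that a model $M$ *certifies* $(a,b)$ if there is an $X$-sequence $(e_j)$ over $M$ with $e_0=b$ and $ae_j\equiv_M ab$ for all $j$. Call such a sequence a *certificate*. Lemma 5.3(b), (K3) and (K1) give:

> **(‡)** If $M$ certifies $(a,b)$ and $(b,M)$ is an $X$-pair, then $a\downarrow^K_M b$.

**Proposition 6.2.** *If $a\downarrow b$ and $X$ is any minimal class of $b$, there is $M$ minimal for $ab$ with $[b/M]=X$ and $a\downarrow^K_M b$.*

*Proof.* By Lemma 6.1 and an automorphism over $b$, choose $N$ with $[b/N]=X$ and $a\downarrow^K_N b$. By Lemma 5.3(a), (K4) and an automorphism over $Nb$, the model $N$ certifies $(a,b)$. Let $I$ be a certificate.

Apply Lemma 5.3(c) with $d=aI$ to obtain $M$. By (†), $I$ is still a certificate over $M$, so (‡) applies. By Lemma 5.1(d), $M$ is minimal for $ab$. ∎

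Such an $M$ is also minimal for $a$, and $b\downarrow^K_M a$ by (K1). So $b\downarrow a$. This proves part (3).

### The independence theorem

**Lemma 6.3.** *Suppose $b\equiv_N b'$ for some model $N$, $c\downarrow bb'$, and $a\downarrow bc$. Then some $a'\downarrow b'c$ satisfies $a'b'\equiv ab$ and $a'c\equiv ac$.*

*Proof.* Choose a minimal class $X\subseteq[bb'/N]$ of $bb'$. Proposition 6.2 gives $M$ minimal for $cbb'$ with $[bb'/M]=X$ and $c\downarrow^K_M bb'$. By (†), $b\equiv_M b'$.

Since $M$ is minimal for $bc$, we may move $a$ over $bc$ so that $a\downarrow^K_M bc$. Choose $\tilde a$ with $\tilde ab'\equiv_M ab$. Apply (K2) to $\tilde a\downarrow^K_M b'$, $a\downarrow^K_M c$ and $b'\downarrow^K_M c$. This gives $a'\downarrow^K_M b'c$ with the required types. Since $M$ is minimal for $b'c$, we have $a'\downarrow b'c$. ∎

We now prove part (4). Let $a_0\equiv^L a_1$, $a_0\downarrow b$, $a_1\downarrow c$ and $b\downarrow c$.

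*Step 0: reduction to models.* By extension and symmetry, enlarge $b,c$ to independent models. By (LE), move $a_0,a_1$ within their Lascar types over the old $b,c$, respectively, to keep the hypotheses. Next enlarge $a_0$ to a model independent from $b$, and enlarge $a_1$ to a Lascar equivalent model. By (LE), move the latter within its Lascar type over $a_1$ so that it is independent from $c$.

So we may assume that all four tuples enumerate models. It now suffices to find $a\downarrow bc$ with $ab\equiv a_0b$ and $ac\equiv a_1c$.

*Step 1: a solution with $b$ replaced by some $b^*\equiv^L b$.* By Proposition 6.2, take $M$ minimal for $a_1c$ with $a_1\downarrow^K_M c$. Since $b\downarrow a_0$ and $a_0\equiv a_1$, Lemma 6.1 gives $b'\downarrow^K_M a_1$ with $a_1b'\equiv a_0b$. Choose $a''b''\equiv_M a_1b'$ with $b''\downarrow^K_M c$.

Amalgamate $\operatorname{tp}(a''/Mb'')$ and $\operatorname{tp}(a_1/Mc)$ by (K2), and move the realization to $a_1$ over $Mc$. We obtain $b^*$ with
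$$a_1b^*\equiv a_0b,\qquad b^*\downarrow^K_M c,\qquad a_1\downarrow^K_M b^*c.$$
Since $M$ is minimal for $c$ and for $a_1$, Lemma 6.1 and symmetry give $b^*\downarrow c$ and $a_1\downarrow b^*c$.

Let $\sigma$ be a Lascar strong automorphism with $\sigma a_0=a_1$. Then $\sigma b$ and $b^*$ have the same type over the model $a_1$. So $b^*\equiv^L b$.

*Step 2: transport from $b^*$ to $b$.* Let $(c_i)$ be an $X$-sequence starting with $c$, for a minimal class $X$ of $c$. By Lemma 6.1, there are $e,e'$ with $ec_i\equiv b^*c$ and $e'c_i\equiv bc$ for all $i$. As $c$ is a model, $e\equiv^L b^*\equiv^L b\equiv^L e'$.

Choose $e=e_0,\dots,e_n=e'$ so that consecutive terms have the same type over some model. Extract from $(c_i)$ a sequence indiscernible over $e_0\dots e_n$, and let $c'$ be its first term. The new sequence is again an $X$-sequence. Hence
$$e_0\dots e_n\downarrow c',\qquad e_0c'\equiv b^*c,\qquad e_nc'\equiv bc.$$

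By Step 1, some $a\downarrow e_0c'$ satisfies $ae_0\equiv a_0b$ and $ac'\equiv a_1c$. Applying Lemma 6.3 $n$ times gives $a'\downarrow e_nc'$ with $a'e_n\equiv a_0b$ and $a'c'\equiv a_1c$. Finally, move $e_nc'$ to $bc$. This proves part (4).

### Witnessing

Let $(b_i)_{i<\omega}$ be indiscernible with $b_i\downarrow b_{<i}$. We show that it is Kim-Morley over a model minimal for $b_0$. Part (5) then follows from (K3).

Fix a minimal class $X$ of $b_0$ and a model $M_0$.

*Claim. For each $n$, some conjugate $M$ of $M_0$ certifies $(b_{<i},b_i)$ for all $i<n$.*

The case $n=0$ is trivial. Suppose $M$ works for $n$. Apply Lemma 5.1(c) to the tuple consisting of $b_{<n}$ and the certificates. By (†), we may then assume that $M$ is minimal for $b_{<n}$. So $M\downarrow b_{<n}$.

By Lemma 5.3, there are $N$ and an $X$-sequence $J=(e_j)$ over $N$, starting with $b_n$, such that $N$ is minimal for $J$ and $J$ is Kim-Morley over $N$. Since $b_{<n}\downarrow b_n$, Lemma 6.1 and (K4) give $d\downarrow^K_N J$ with $de_j\equiv b_{<n}b_n$ for all $j$. Moving $N$ and $J$, we may assume $d=b_{<n}$. Thus $b_{<n}\downarrow J$.

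Choose $M'\equiv_N M$ with $M'\downarrow^u_N J$. Then $M'\equiv^L M$ and $M'\downarrow J$. Also $[J/M']\subseteq[J/N]$, so $J$ is an $X$-sequence over $M'$. Part (4) gives $M''$ with $M''\equiv_{b_{<n}}M$ and $M''\equiv_J M'$.

Extract from $J$ an $M''b_{<n}$-indiscernible sequence. It is an $X$-sequence over $M''$, and its first term realizes $\operatorname{tp}(b_n/b_{<n})$. Move that term to $b_n$ over $b_{<n}$. The image of $M''$ works for $n+1$, which proves the claim.

Certification is type-definable in $(M,a,b)$, being the projection of a type-definable condition. It is also preserved on passing to subtuples of $a$. So compactness gives one model $M$ certifying every $(b_{<i},b_i)$. By Ramsey's theorem, compactness and an automorphism, we may assume that $(b_i)$ is $M$-indiscernible.

Apply Lemma 5.3(c), with $d$ consisting of $(b_i)$ and all the certificates. By (†), we may assume in addition that $(b_0,M)$ is an $X$-pair. Then every $(b_i,M)$ is an $X$-pair, and (‡) gives $b_{<i}\downarrow^K_M b_i$. By symmetry the sequence is Kim-Morley over $M$. This proves part (5).

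### Comparison with the earlier definitions

If $A$ is a model, it is minimal over $A$ for every tuple, since every model under consideration contains it. So $\downarrow_A$ is $\downarrow^K_A$.

Generic dividing implies dividing. Hence every nonforking Morley sequence over $A$ satisfies the hypothesis of part (5). In [DKR], Kim-dividing means inconsistency along some nonforking Morley sequence. It therefore equals generic dividing whenever $\operatorname{tp}(b/A)$ has such a sequence. Together with extension, this proves part (1).

### Transitivity

We now write $[a/C]_A$ for the class computed in $L(A)$. The relation $C\downarrow_A a$ says that $[a/C]_A$ avoids a certain set of formulas, which depends only on $\operatorname{tp}(a/A)$.

Assume $a\downarrow_A B$ and $a\downarrow_B c$. By extension and symmetry, there is a model $N\supseteq B$ with $N\downarrow_A a$. Working in $L(B)$, take a minimal class $X\subseteq[a/N]_B$ and an $X$-sequence $(a_i)$ starting with $a$. Then $[a_i/a_{<i}]_A\subseteq[a/N]_A$, so $a_{<i}\downarrow_A a_i$.

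Since $c\downarrow_B a$, Lemma 6.1 gives $c'$ with $c'a_i\equiv_B ca$ for all $i$. Thus $\operatorname{tp}(Bc/Aa)$ is consistent along $(a_i)$. Witnessing over $A$ gives $Bc\downarrow_A a$. This proves part (6).

### Local character

Let $a$ be finite. Take $N\supseteq B$ minimal for $a$ over $B$, and put $X=[a/N]_B$.

For $\varphi\in X$, the type saying $w\equiv_B N$ and $[a/w]_B\subseteq X\setminus\{\varphi\}$ is inconsistent. By compactness, there are a consistent $L(B)$-formula $\theta_\varphi(w)$ and a finite set $F_\varphi$ of $L(B)$-formulas outside $X$ such that
$$\models\theta_\varphi(w)\ \Longrightarrow\ [a/w]_B\text{ meets }F_\varphi\cup\{\varphi\}.$$

By a Löwenheim–Skolem argument, choose $M\prec N$ of size at most $|T|$ such that, with $A=M\cap B$:

* $N\downarrow^u_M a$;
* if $\varphi\in X$ is over $A$, then $\theta_\varphi$ and $F_\varphi$ are over $A$.

Suppose $M'\supseteq A$ is a model with $[a/M']_A\subseteq[a/M]_A$, and let $\varphi\in[a/M]_A$. The model $M'$ realizes $\theta_\varphi$, and $[a/M']_A$ avoids $F_\varphi$. So $\varphi\in[a/M']_A$.

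Hence $M$ is minimal for $a$ over $A$. Since $B\downarrow^K_M a$, we get $B\downarrow_A a$. This proves part (7) and completes the proof of Theorem C. ∎

### Proof of Corollary D

Work over $A$. First suppose that $a\equiv^L c$ and $a\downarrow c$. Take a model $M\downarrow a$, and take $M'$ with $M'c\equiv^L Ma$. The independence theorem gives $M''$ with
$$M''a\equiv Ma\equiv M'c\equiv M''c.$$
So $a\equiv_{M''}c$.

Now let $a\equiv^L b$. By existence and (LE), choose $c\equiv^L a$ with $c\downarrow ab$. The previous paragraph applies to both $(a,c)$ and $(b,c)$, giving the two models. The converse is immediate.

Thus Lascar equivalence over $A$ is type-definable on tuples of every length, which is G-compactness over $A$. ∎
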